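\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfm}{\mathsf m}
\newcommand{\sfr}{\mathsf r}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\title{The stochastic Ginzburg--Landau equation without detailed balance:\\ KPZ universality of the phase}
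\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the phase of the one-dimensional complex Ginzburg--Landau equation, forced by a weak space-time white noise and without detailed balance, is governed by the KPZ equation. This was predicted for noisy oscillating media and has been observed in polariton condensates. The approximation is pathwise and has a polynomially small error. It holds on domains of any polynomial size, for times that exceed the KPZ crossover time by a power of the noise strength. We deduce that on these time scales the phase has fluctuations of order $t^{1/3}$ with a Tracy--Widom law. On domains of the size of the crossover length, we identify the statistics of the phase at all later polynomial times.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the stochastic complex Ginzburg--Landau equation on the circle $\T_L=\R/L\mathbb Z$,
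\begin{equation}\label{eq:GL}
\D_tu=(1+\ii a)\D_x^2u+F(|u|^2)u+\eps\xi\,.
\end{equation}
The real and imaginary parts of $\xi$ are independent space-time white noises, and $\eps>0$ is small. The function $F\colon\R_+\to\mathbb C$ is smooth and satisfies $F(1)=0$ and $F'(1)=-(1+\ii b)$. The standard example is $F(r)=(1+\ii b)(1-r)$. The real parameters $a,b$ are subject to
\begin{equation}\label{eq:ass}
\nu=1+ab>0\,,\qquad \lambda=b-a\neq0\,.
\end{equation}
The first condition is the Benjamin--Feir--Newell criterion for the stability of the condensate $u=1$. The second one breaks detailed balance. Indeed, the standard example with $a=b$ is the equation of Mackowiak and Minguella \cite{MM26}, with a chemical potential in place of the trap. Its drift is a complex multiple of a gradient, it preserves the complex $\Phi^4$ measure, and \cite{MM26} relates it to the purely dissipative dynamics by a rotation of time. Condensates that are maintained by pumping and losses have $a\ne b$. No invariant measure is then known explicitly, and the large-scale behaviour is expected to be different.

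A plane wave with small wave number $k$ rotates with frequency $\lambda k^2+O(k^4)$, and long-wave perturbations of $u=1$ relax at rate $\nu k^2$. One therefore expects the phase of $u$, at times $\eps^{-4}$ and distances $\eps^{-2}$, to solve the Kardar--Parisi--Zhang equation
\begin{equation}\label{eq:KPZ}
\D_th=\nu\D_x^2h+\lambda(\D_xh)^2+\sigma\zeta\,,\qquad\sigma=\sqrt{1+b^2}\,,
\end{equation}
where $\zeta$ is a real space-time white noise. We set $\gamma=\lambda/\nu$. By the solution of \eqref{eq:KPZ} we mean the Cole--Hopf solution $h=\gamma^{-1}\log Y$, where $\D_tY=\nu\D_x^2Y+\gamma\sigma Y\zeta$ in the It\^o sense.

\subsection{Main results}

Throughout the paper we assume \eqref{eq:ass}, fix an arbitrary $K\ge3$, and set $c=1/400$. We take
\begin{equation}\label{eq:data}
\eps^{-2}\le L\le\eps^{-K}\,,\qquad u(0,x)=\exp\big(\ii h_0(\eps^2x)\big)\,,\qquad\|h_0\|_{C^3}\le K\,,
\end{equation}
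with $h_0$ real and $\eps^2L$-periodic. Equation \eqref{eq:GL} has a unique maximal continuous mild solution. As long as it does not vanish, we denote by $\vartheta$ its continuous argument, with $\vartheta(0,x)=h_0(\eps^2x)$.

\begin{theorem}\label{thm:main}
There are a deterministic frequency $\omega_\eps=O(\eps^2)$, independent of $h_0$, and a white noise $\zeta$ on $\R_+\times\T_{\eps^2L}$, built from $\xi$, with the following property. Let $h$ solve \eqref{eq:KPZ} with initial condition $h_0$. For every $D$, with probability at least $1-C_D\eps^D$, the solution $u$ exists and does not vanish up to time $\eps^{-4-c}$, and
\begin{equation}\label{eq:main}
\sup_{t\le\eps^{-4-c}}\ \sup_{x\in\T_L}\Big(\big||u(t,x)|-1\big|+\big|\vartheta(t,x)-\omega_\eps t-h(\eps^4t,\eps^2x)\big|\Big)\le\eps^{1/40}\,.
\end{equation}
\end{theorem}

\begin{proof}
In Section~\ref{sec:system} we write $u=\e^{\ii\Theta}(1+\eps V)$. Proposition~\ref{prop:corr} provides $\omega_\eps$ and the field $Z=\e^{\gamma(\Theta-\omega_\eps t)}$. By Proposition~\ref{prop:global}, with the stated probability $|V|\le2\eps^{-1/1000}$ and $|\log Z-\log Y^0|\le\eps^{1/30}$, where $Y^0$ solves \eqref{eq:SHE}. After rescaling, $\gamma^{-1}\log Y^0$ is the solution of \eqref{eq:KPZ}. Since $\vartheta=\Theta+\arg(1+\eps V)$, the result follows.
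\end{proof}

The time interval in \eqref{eq:main} is unbounded on the scale of \eqref{eq:KPZ}. We can therefore read off the exponent $1/3$ and the limiting distribution directly for \eqref{eq:GL}.

\begin{theorem}\label{thm:TW}
Let $u(0)=1$ and $L\ge\eps^{-2-2c}$, and set $\Gamma=(\gamma\sigma)^4/(2\nu)$. If $t_\eps\le\eps^{-4-c}$ and $T_\eps=\eps^4t_\eps\to\infty$, then
\[
\frac{2}{(\Gamma T_\eps)^{1/3}}\Big(\gamma\big(\vartheta(t_\eps,0)-\omega_\eps t_\eps\big)+\frac{\Gamma T_\eps}{24}\Big)
\]
converges in law to the GOE Tracy--Widom distribution.
\end{theorem}

\begin{proof}
We use the following case of the convergence of the KPZ equation to the KPZ fixed point \cite{QS23,Vir20}. If $\D_t\mathcal Z=\frac12\D_x^2\mathcal Z+\mathcal Z\zeta$ on $\R$ and $\mathcal Z(0)=1$, then $2t^{-1/3}(\log\mathcal Z(t,0)+t/24)$ converges in law to the GOE Tracy--Widom distribution. On the line, scaling shows that $Y(T,0)$ has the law of $\mathcal Z(\Gamma T,0)$.

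By Theorem~\ref{thm:main}, it remains to compare the line with the circle of length $\mathfrak L=\eps^2L\ge T_\eps^2$. Let the two noises agree on $(-\mathfrak L/2,\mathfrak L/2)$. Both solutions dominate the solution with Dirichlet conditions on this interval. At $(T_\eps,0)$ each of the two differences has mean at most $C\e^{-\mathfrak L^2/(CT_\eps)}\le C\e^{-T_\eps^3/C}$, since this mean is an exit probability of Brownian motion. The solution on the line exceeds $\e^{-CT_\eps}$ with probability tending to one. The ratio of the two solutions thus tends to $1$ in probability.
\end{proof}

On a circle of the size of the crossover length, our estimates can be iterated for an arbitrary polynomial time.

\begin{theorem}\label{thm:steady}
Let $L=\mathfrak L\eps^{-2}$ with $\mathfrak L\ge1$ fixed. For every $D$, with probability at least $1-C_D\eps^D$, the solution $u$ exists and does not vanish up to time $2\eps^{-K}$. If $t_\eps\le\eps^{-K}$ and $\eps^4t_\eps\to\infty$, then the field
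\[
(t,x)\mapsto\vartheta(t_\eps+\eps^{-4}t,\eps^{-2}x)-\vartheta(t_\eps,0)-\omega_\eps\eps^{-4}t
\]
converges in law, locally uniformly on $\R_+\times\T_{\mathfrak L}$, to the solution of \eqref{eq:KPZ} started from a Brownian bridge of variance $\sigma^2/(2\nu)$ per unit length.
\end{theorem}

\begin{proof}
The first claim is part of Proposition~\ref{prop:global}. Fix $S>0$, and let $t_i$ be the last of the times defined in Section~\ref{sec:compare} that precedes $t_\eps-\eps^{-4}S$. By the same proposition, we may replace $\vartheta-\omega_\eps t$ by $\gamma^{-1}\log Y^i$, where $Y^i$ solves \eqref{eq:SHE} from time $t_i$ on. On a fixed circle, the law of $Y(t)/\int Y(t)$ on continuous functions converges as $t\to\infty$ to a unique invariant law, uniformly in the initial condition \cite{GK24}. Under this law, $h-h(0)$ is the Brownian bridge of the statement \cite{BG97,FQ15}. We conclude by the Markov property and the continuity of $Y$ in its initial condition, letting $\eps\to0$ and then $S\to\infty$.
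\end{proof}

\begin{remark}
We comment on the scope of these results.
\begin{enumerate}
\item The limit depends on $F$ only through $b$. Neither $a$, $b$ nor $b-a$ is assumed to be small.
\item Equation \eqref{eq:GL} needs no renormalisation, but its limit does. In the time units of \eqref{eq:KPZ}, the frequency $\omega_\eps$ is a counterterm of order $\eps^{-2}$.
\item We prove nothing about $t\to\infty$ at fixed $\eps$. In that regime, zeros of $u$ are expected to end the KPZ behaviour after an exponentially long time \cite{HSD17}. We do not treat traps or higher dimensions, and we have not optimised the exponents.
\end{enumerate}
\end{remark}

\subsection{Strategy of proof}

In polar coordinates, \eqref{eq:GL} becomes a singular system with multiplicative noise and no maximum principle. We avoid these coordinates. Instead we introduce a smooth auxiliary phase $\Theta$ which relaxes towards the phase of $u$. The slope of $\Theta$ and the field $\e^{-\ii\Theta}u-1$ solve a closed parabolic system. This system is not singular, and its noise is additive because complex white noise is invariant under adapted rotations.

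The field $Z=\e^{\gamma(\Theta-\omega_\eps t)}$ satisfies a heat equation up to terms of order $\eps$, and these must be controlled for a time $\eps^{-4}$. We remove the terms of order $\eps$, $\eps^2$ and $\eps^3$ by solving three Poisson equations for the generator of the linearised system. The only obstructions come from its slow mode. At the first order the obstruction determines $\nu$, and at the second it determines $\gamma$. At the third order there is none, by reflection symmetry. The terms of order $\eps^4$ only need a law of large numbers. The noise of \eqref{eq:KPZ} appears as the martingale part of the first corrector.

We then compare $Z$ with the stochastic heat equation on time intervals slightly shorter than $\eps^{-4}$. Since the limiting equation has a comparison principle, the relative errors made on successive intervals merely add up. This allows us to go beyond the crossover time. The same comparison gives back the a priori bounds on which it rests.

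\subsection{Literature}

The reduction of an oscillating medium to an equation for its phase goes back to Kuramoto and Tsuzuki \cite{KT76}. Grinstein, Mukamel, Seidin and Bennett \cite{GMSB93} argued that noise puts such media in the universality class of \cite{KPZ86}. For driven condensates described by \eqref{eq:GL}, this prediction was developed in \cite{ASC15,GJW14,HSAD15}. Tracy--Widom statistics were found numerically in \cite{SCM18}, and KPZ scaling was measured in a polariton condensate by Fontaine et al.\ \cite{Fon22}. To our knowledge, no proof was available.

Without noise, the stability of the condensate and the validity of phase equations are well understood, see \cite{BK92,MS04,DSSS09}. With noise and detailed balance, convergence to the Gibbs measure in one dimension was proved in \cite{BDF18}, and the singular equations are constructed in \cite{MM26} and the works cited there. The derivation of the stochastic Ginzburg--Landau equation as an amplitude equation is a separate problem, for which we refer to \cite{LS26}.

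Convergence to the KPZ equation was first proved for the exclusion process by Bertini and Giacomin \cite{BG97}. The closest results to ours are those of Hairer and Quastel \cite{HQ18} and Hairer and Xu \cite{HX19}. They use regularity structures to treat scalar growth models with a non-linear function of the slope, on bounded macroscopic domains and time intervals. The method of energy solutions \cite{GJ14,GP16} relies on an explicit invariant measure. Neither framework covers \eqref{eq:GL} as it stands. Tracy--Widom limits beyond the crossover scale are known for certain non-integrable polymers \cite{KQ18}.

Several of our tools have precedents. Approximate Cole--Hopf transformations were used for particle systems in \cite{DT16,Yan23}. The use of Poisson equations to replace additive functionals by martingales is classical \cite{KV86}, and Proposition~\ref{prop:corr} plays the role of the second order Boltzmann--Gibbs principle of \cite{GJ14}. A phase defined by a relaxation equation appears in the study of stochastic travelling waves \cite{KS14}.

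\subsection{Notations}

Constants $C$ may depend on $a$, $F$, $K$ and on the indices they carry, but not on $\eps$, $L$ or $h_0$. We always assume that $\eps$ is small. Functions on $\T_L$ are viewed as periodic functions on $\R$, and a prime denotes $\D_x$.

\medskip\noindent\textit{Probability.} We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, $2\le q<\infty$, and $\|\cdot\|_\infty$ for the supremum in space. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_D\eps^D$ for every $D$. If $\|X\|_q\le C_q\eps^\alpha$ for all $q$, then $|X|\le\eps^{\alpha'}$ w.o.p.\ for each $\alpha'<\alpha$. Our bounds being uniform, we may intersect polynomially many such events.

\medskip\noindent\textit{Scales.} We set
\[
\kappa=10^{-3}\,,\qquad\ell^2=\lceil\eps^{-4+1/25}\rceil\,.
\]
A \emph{grid point} is a point $(t,x)$ with $t\in\mathbb N$ and $x\in(L/\lceil L\rceil)\mathbb Z$.

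\medskip\noindent\textit{Kernels.} We let $G(x)=\frac12\e^{-|x|}$, with symbol $\hat G(k)=(1+k^2)^{-1}$. We write $H_t$ for the operator $\e^{t\nu\D_x^2}$ and for its kernel on $\R$.

\section{The modulated system}\label{sec:system}

We define the auxiliary phase by
\begin{equation}\label{eq:Theta}
\D_t\Theta=\D_x^2\Theta+G*\operatorname{Im}(\e^{-\ii\Theta}u)\,,\qquad\Theta(0,x)=h_0(\eps^2x)\,.
\end{equation}
This equation has a unique adapted solution as long as $u$ exists, and $\D_t\Theta$ and $\D_x^3\Theta$ are continuous. We define a continuous field $U=(U_0,U_1,U_2)$ with values in $\R^3$ by
\[
(1-\D_x^2)\D_x\Theta=\eps U_0\,,\qquad u=\e^{\ii\Theta}(1+\eps V)\,,\qquad V=U_1+\ii U_2\,.
\]
Then $\|U(0)\|_\infty\le C\eps$, and
\begin{equation}\label{eq:pm}
\D_x\Theta=\eps\sfp\,,\quad\D_t\Theta=\eps\sfm\,,\qquad\text{where}\quad\sfp=G*U_0\,,\quad\sfm=G'*U_0+G*U_2\,.
\end{equation}
Let $\dot W_1+\ii\dot W_2=\e^{-\ii\Theta}\xi$, with $\Theta$ set to $0$ after a possible explosion. By L\'evy's theorem, $\dot W_1$ and $\dot W_2$ are independent white noises. We extend them independently to negative times, and we put $W=(0,W_1,W_2)$.

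Testing \eqref{eq:GL} against $\e^{-\ii\Theta}$ times a smooth function, we find
\begin{align*}
\D_tU_0&=U_0''+U_2'\,,\\
\D_tV&=(1+\ii a)V''-a\sfp'-2(1+\ii b)U_1-\ii G*U_2+\eps N+\dot W_1+\ii\dot W_2\,,
\end{align*}
with
\begin{equation}\label{eq:N}
\begin{aligned}
N={}&(1+\ii a)\big(2\ii(\sfp V)'-\ii\sfp'V-\sfp^2(1+\eps V)\big)-\ii\sfm V\\
&+\eps^{-2}\big(F(|1+\eps V|^2)(1+\eps V)+2\eps(1+\ii b)U_1\big)\,.
\end{aligned}
\end{equation}
We identify $N$ with $(0,\operatorname{Re}N,\operatorname{Im}N)$. When $\eps\|U\|_\infty\le1$, it has the form $N^0+\D_xN^1$ with $|N^0|+|N^1|\le C\|U\|_\infty^2$. Taylor's formula also gives
\[
N=N_2+\eps N_3+\eps^2N_4+\eps^3\tilde N\,,\qquad|\tilde N|\le C\|U\|_\infty^5\,,
\]
where $N_j$ is homogeneous of degree $j$ in $U$ and does not depend on $\eps$. The system now reads
\begin{equation}\label{eq:U}
\mathrm dU=(\cL U+\eps N)\dd t+\mathrm dW\,,\qquad
\cL(k)=\begin{pmatrix}-k^2&0&\ii k\\-\ii ak\hat G&-2-k^2&ak^2\\0&-2b-ak^2&-k^2-\hat G\end{pmatrix}.
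\end{equation}
Its drift commutes with the reflection $U(x)\mapsto RU(-x)$, where $R=\operatorname{diag}(-1,1,1)$.

\begin{lemma}\label{lem:spec}
For $k\ne0$, the eigenvalues of $\cL(k)$ have negative real part. The eigenvalues of $\cL(0)$ are $0,-1,-2$. Near $k=0$, the eigenvalue $\mu(k)$ issued from $0$ is smooth, real and even, and $\mu(k)=-\nu k^2+O(k^4)$. Its eigenvector $r(k)$, normalised by $r_0(k)=1$, satisfies $r(0)=(1,0,0)$ and $r(-k)=-Rr(k)$.
\end{lemma}

\begin{proof}
For $k\neq0$, put $\theta=\hat GU_0/(\ii k)$ and $w=U_2+\theta$. The linear equation becomes
\[
\frac{\mathrm d}{\mathrm dt}\binom{U_1}{w}=\begin{pmatrix}-2-k^2&ak^2\\-2b-ak^2&-k^2\end{pmatrix}\binom{U_1}{w}\,,\qquad\dot\theta=-(k^2+\hat G)\theta+\hat Gw\,.
\]
The matrix has trace $-2-2k^2$ and determinant $2\nu k^2+(1+a^2)k^4>0$. This gives the claims on the eigenvalues. Those on $r$ follow from the form of $\cL(0)$ and from $\cL(-k)=R\cL(k)R$.
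\end{proof}

We write $S_t$ for $\e^{t\cL}$ and for its kernel on $\R$, and $\Pi$ for the projection on the last two components. The stationary solution of the linear equation on $\T_L$ is
\[
\Psi(t)=\int_{-\infty}^tS_{t-s}\dd W(s)\,.
\]
The next lemma is proved in Appendix~\ref{app:kernels}.

\begin{lemma}\label{lem:kernel}
For all $t>0$ and $j,M\in\mathbb N$,
\begin{equation}\label{eq:S}
\int_\R\Big(1+\frac{|y|}{\sqrt{1+t}}\Big)^M\Big(|\D^jS_t(y)|+\sqrt{1+t}\,|\D^jS_t(y)\Pi|\Big)\dd y\le C_{j,M}\,t^{-j/2}\,.
\end{equation}
The covariance of $\Psi(t)$ is bounded by $C$, both as a function and as an operator on $L^2(\T_L)$. With $s_1=\eps^{-9/5}$, w.o.p.\ we have $\|\Psi(t)\|_\infty\le\eps^{-\kappa/2}$ and $\|S_{s_1}\Psi(t)\|_\infty\le\eps^{1/4}$ for all $0\le t\le\eps^{-K-5}$.
\end{lemma}

\section{Correctors and the renormalisation constant}\label{sec:corr}

\begin{definition}
A \emph{kernel} of degree $n$ is a finite measure $Q$ on $\R^n$ with values in the real $n$-linear forms on $\R^3$, symmetric under permutations of its $n$ arguments. It defines the monomial
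\[
Q(U)(x)=\int Q(\mathrm dy)\big[U(x+y_1),\dots,U(x+y_n)\big]\,,
\]
whose symbol is $\hat Q(k)=\int\e^{\ii k\cdot y}Q(\mathrm dy)$. A \emph{polynomial} is a finite sum of monomials and a constant. It is
\begin{itemize}
\item \emph{regular} if the first derivatives of its kernels are finite measures;
\item \emph{localised} if its kernels have moments of all orders, as do their first derivatives when it is also said to be regular;
\item \emph{even}, respectively \emph{odd}, if $\hat Q(-k)R^{\otimes n}=\hat Q(k)$, respectively $-\hat Q(k)$, for each of its kernels. Constants are even.
\end{itemize}
\end{definition}

For example, $\sfp$ is odd and $\sfm$ is even. If $\chi$ is regular, an integration by parts shows that $\D_x\chi$ and the directional derivatives $\mathrm D\chi[N_j]$ are polynomials. They are localised if $\chi$ is, and $\mathrm D\chi[N_j]$ has the parity of $\chi$.

We denote by $\wick Q$ the monomial Wick ordered with respect to the covariance of $\Psi(0)$. This covariance is bounded and reflection invariant. Passing between ordinary and Wick monomials therefore preserves the three properties above. Polynomials may depend on $L$ through this operation, but the norms of their kernels are bounded uniformly in $L$.

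Let $\cA$ be the generator of $\Psi$. If all derivatives of $Q$ are integrable, then $\cA\wick Q$ is the Wick monomial with symbol $\hat Q(k)\cL_n(k)$, where
\[
\cL_n(k)=\sum_{i=1}^n1\otimes\dots\otimes\cL(k_i)\otimes\dots\otimes1\,.
\]
For $\chi=\wick Q$, It\^o's formula then gives
\begin{equation}\label{eq:Ito}
\mathrm d\chi(U)=\big(\cA\chi+\eps\,\mathrm D\chi[N]\big)\dd t+\mathrm D\chi[\mathrm dW]\,,
\end{equation}
after testing in $x$. If $\chi$ is only regular and $f$ is a polynomial, we write $\cA\chi=f$ to mean that \eqref{eq:Ito} holds with $f$ in place of $\cA\chi$.

For a localised kernel we define, near $k=0$, the \emph{slow symbol}
\[
s(k)=\hat Q(k)\big[r(k_1),\dots,r(k_n)\big]\,.
\]
It is smooth and symmetric. If $Q$ is even, Lemma~\ref{lem:spec} gives
\begin{equation}\label{eq:parity}
s(-k)=(-1)^ns(k)\,.
\end{equation}

\begin{lemma}\label{lem:Poisson}
Let $Q$ be an even localised kernel of degree $n$. In each of the following cases there are regular Wick monomials $\chi$ and $g$ of degree $n$, with $\chi$ even and $g$ odd, such that
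\[
\wick Q+\cA\chi=\D_xg\,.
\]
\begin{enumerate}
\item $n=1$ and $s(k)=O(k^3)$. Then $g=0$ and $\chi$ is localised.
\item $n=2$ and $s(0)=0$. Then $\chi$ and $g$ are localised.
\item $n\in\{1,3\}$, with no further condition.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{High frequencies.} Let $Q_t$ have symbol $\hat Q\e^{t\cL_n}$. By \eqref{eq:S}, the kernel $\int_0^1Q_t\dd t$ is regular and localised. Moreover,
\[
\cA\int_0^1\wick{Q_t}\dd t=\wick{Q_1}-\wick Q\,.
\]
To see this, apply \eqref{eq:Ito} to the integral over $[\theta,1]$ and let $\theta\to0$. The kernels and their first derivatives converge in total variation, and $\wick{Q_\theta}(U)\to\wick Q(U)$ because $U$ is continuous. We may therefore replace $Q$ by $Q_1$, whose symbol is a Schwartz function. This multiplies $s$ by $\e^{\Lambda}$, where $\Lambda(k)=\sum_i\mu(k_i)$, and so does not affect the assumptions.

\textit{Fast modes.} Let $P(k)$ be the spectral projection of $\cL(k)$ on $r(k)$, and let $P_n=P(k_1)\otimes\dots\otimes P(k_n)$. Let $\psi$ be a smooth radial cut-off, equal to $1$ near $0$ and with small support. By Lemma~\ref{lem:spec}, $\cL_n(k)$ is invertible for $k\ne0$, and it is invertible on the range of $1-P_n$ near $0$. Its inverse and the derivatives of its inverse are bounded at infinity. Thus $\hat Q(1-\psi P_n)\cL_n^{-1}$ is a Schwartz function, and it only remains to treat $\psi\hat QP_n$.

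\textit{Slow mode.} On this rank one part, $\cA$ acts as multiplication by $\Lambda$, and $\D_x$ as multiplication by $\ii\sum_ik_i$. It suffices to write, near $k=0$,
\[
s=\Lambda\alpha+(k_1+\dots+k_n)\beta\,,
\]
in such a way that $\psi\alpha$ and $\psi\beta$ have integrable Fourier transforms. If $\alpha$ and $\beta$ are smooth, the resulting kernels are localised.

In the first case, $\alpha=s/\mu$ is smooth. For a general kernel of degree one, \eqref{eq:parity} shows that subtracting a real multiple of $\sfp'$ brings us back to this case.

In the second case, $k\mapsto s(k,-k)$ is even and vanishes at $0$. Hence $\alpha=s(k_1,-k_1)/(2\mu(k_1))$ is smooth. The function $s-\Lambda\alpha$ vanishes on the line $k_1+k_2=0$, so it is $k_1+k_2$ times a smooth function.

If $n=3$, then $s$ is odd and symmetric. Therefore $s=(k_1+k_2+k_3)\beta+O(|k|^3)$ for some constant $\beta$. The corresponding $\alpha$ satisfies $|\D^j\alpha(k)|\le C_j|k|^{1-|j|}$. The part of $\psi\alpha$ supported in $|k|\simeq2^{-m}$ thus has a Fourier transform with $L^1$ norm at most $C2^{-m}$, which is summable. The kernel is regular since its symbol has compact support.

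Finally we symmetrise the kernels, take real parts, and keep the even part of $\chi$ and the odd part of $g$. These operations preserve the equation.
\end{proof}

\begin{proposition}\label{prop:corr}
There are a number $\omega_\eps=O(\eps^2)$ and regular polynomials
\[
\chi=\eps\chi_1+\eps^2\chi_2+\eps^3\chi_3\,,\qquad g=\eps^2g_2+\eps^3g_3\,,
\]
with $\chi_n$ and $g_n$ of degree $n$, such that $Z=\exp(\gamma(\Theta-\omega_\eps t))$ satisfies
\begin{equation}\label{eq:Z}
\mathrm d\big(Z(1+\chi)\big)=\Big(\nu Z''+(Zg)'+Z(\eps^4\sfr+\eps^5\tilde\sfr)\Big)\dd t+Z\,\mathrm D\chi[\mathrm dW]\,.
\end{equation}
Here $\sfr$ is a polynomial of degree $4$, we have $\E g_2(\Psi)=\E\sfr(\Psi)=0$, and $|\tilde\sfr|\le C(1+\|U\|_\infty)^5$ when $\eps\|U\|_\infty\le1$. The linear polynomial $\chi_1$ is localised, and
\begin{equation}\label{eq:chi1}
\hat\chi_1(0)\,\Pi=\gamma\,(0,-b,1)\,.
\end{equation}
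\end{proposition}

\begin{proof}
We look for $\gamma\omega_\eps=c_2\eps^2+c_4\eps^4$. By \eqref{eq:pm},
\[
\D_tZ=\gamma(\eps\sfm-\omega_\eps)Z\,,\qquad Z''=(\eps\gamma\sfp'+\eps^2\gamma^2\sfp^2)Z\,,\qquad(Zg)'=(g'+\eps\gamma\sfp g)Z\,.
\]
Since $Z$ is differentiable in time, the product rule and \eqref{eq:Ito} show that \eqref{eq:Z} holds at the orders $\eps$, $\eps^2$ and $\eps^3$ provided that
\[
B_1+\cA\chi_1=0\,,\qquad B_2-c_2+\cA\chi_2=g_2'\,,\qquad B_3+\cA\chi_3=g_3'\,,
\]
where
\begin{align*}
B_1&=\gamma(\sfm-\nu\sfp')\,,\\
B_2&=\mathrm D\chi_1[N_2]+\gamma\sfm\chi_1-\nu\gamma^2\sfp^2\,,\\
B_3&=\mathrm D\chi_2[N_2]+\mathrm D\chi_1[N_3]+\gamma\sfm\chi_2-c_2\chi_1-\gamma\sfp g_2\,.
\end{align*}

\textit{First order.} The symbols satisfy $\hat\sfp\,\cL=\ii k\,\hat\sfm$. The slow symbol of $B_1$ is therefore $\gamma\hat G\,(\mu+\nu k^2)/(\ii k)=O(k^3)$. The first case of Lemma~\ref{lem:Poisson} gives $\chi_1$, with $\hat\chi_1\cL=-\hat B_1$. At $k=0$ this reads $\hat\chi_1(0)\cL(0)=-\gamma(0,0,1)$, which yields \eqref{eq:chi1}.

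\textit{Second order.} The polynomial $B_2$ is an even localised monomial of degree two. We take $c_2=\E B_2(\Psi)$, so that $B_2-c_2$ is Wick ordered. Its slow symbol at $0$ is the value of $B_2$ on the constant field $(1,0,0)$. On this field $\sfp=1$, $\sfm=0$, and $N_2=(0,-1,-a)$ by \eqref{eq:N}. Hence
\[
s(0)=\gamma(b-a)-\nu\gamma^2=0\,,
\]
by the choice of $\gamma$. The second case of Lemma~\ref{lem:Poisson} gives $\chi_2$ and $g_2$. Being a Wick monomial, $g_2$ has mean zero.

\textit{Third order.} The polynomial $B_3$ is even and localised, and it is a sum of Wick monomials of degrees one and three. The third case of Lemma~\ref{lem:Poisson} gives $\chi_3$ and $g_3$.

The terms of order $\eps^4$ are
\[
\sfr=\mathrm D\chi_3[N_2]+\mathrm D\chi_2[N_3]+\mathrm D\chi_1[N_4]+\gamma\sfm\chi_3-c_2\chi_2-\gamma\sfp g_3-c_4\,,
\]
and we choose $c_4$ so that $\E\sfr(\Psi)=0$. Each of the finitely many remaining terms is bounded by $C\eps^n(1+\|U\|_\infty)^n$ for some $n\ge5$. They form $\eps^5\tilde\sfr$.
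\end{proof}

\section{Comparison with the stochastic heat equation}\label{sec:compare}

We work up to a time $T$, in one of two situations:
\begin{equation}\label{eq:cases}
\text{(i)}\quad T=\eps^{-4-c}\,,\qquad\qquad\text{(ii)}\quad T=2\eps^{-K}\ \text{ and }\ L\le\eps^{-2-c}\,.
\end{equation}
Let $\tau$ be the minimum of $T$ and of the first time $t$ at which
\begin{equation}\label{eq:tau}
\|U(t)\|_\infty\ge\eps^{-\kappa}\qquad\text{or}\qquad\sup_{(t-\ell^2)_+\le s\le t}\ \sup_{|x-y|\le\ell}\big|\log Z(t,x)-\log Z(s,y)\big|\ge1\,.
\end{equation}
This stopping time is positive and precedes any explosion of $u$. Our aim is to show that $\tau=T$. By \eqref{eq:pm}, up to time $\tau$ we have
\begin{equation}\label{eq:Lip}
|\D_t\log Z|+|\D_x\log Z|\le C\eps^{1-\kappa}\,,
\end{equation}
so it will be enough to estimate $Z$ at grid points.

In the next three lemmas, $x$ and $t_*\le t\le t_*+\ell^2$ are deterministic, and $Z_*=Z(t_*,x)$. All quantities attached to the time $t$ are set to zero outside the event $\{t\le\tau\}$. On this event, stochastic integrals up to time $t$ agree with the integrals stopped at $\tau$. For $t_*\le s\le t\le\tau$,
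\begin{equation}\label{eq:ratio}
\big|\log(Z(s,y)/Z_*)\big|\le1+|x-y|/\ell\,.
\end{equation}
Consequently, for $0<\rho\le\ell^2$, the functions $\phi_j=\D^jH_\rho(x-\cdot)\,Z(s,\cdot)$ satisfy
\begin{equation}\label{eq:test}
\|\phi_j\|_{L^1}\le C_j\rho^{-j/2}Z_*\,,\qquad\|\phi_j\|_{L^2}\le C_j\rho^{-j/2-1/4}Z_*\,.
\end{equation}
Since $\ell\le L$, the same bounds hold for their periodisations. We introduce the real white noise $\dot\cW=\sigma^{-1}(\dot W_2-b\dot W_1)$.

\begin{lemma}\label{lem:mild}
On $\{t\le\tau\}$, at the point $x$,
\begin{equation}\label{eq:mild}
Z(t)=H_{t-t_*}Z(t_*)+\gamma\sigma\eps\int_{t_*}^tH_{t-s}\big(Z\dd\cW(s)\big)+E_1+E_2\,,
\end{equation}
where $\|E_2/Z_*\|_q\le C_q\eps^{1-5\kappa}$ and
\[
E_1=\int_{t_*}^t\Big(\eps^2\D_xH_{t-s}(Zg_2)+\eps^4H_{t-s}(Z\sfr)\Big)\dd s\,.
\]
After division by $Z_*$, the stochastic term in \eqref{eq:mild} has $L^q$ norm at most $C_q\eps(t-t_*)^{1/4}$.
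\end{lemma}

\begin{proof}
The last claim follows from \eqref{eq:test} and the Burkholder--Davis--Gundy inequality. We test \eqref{eq:Z} against $H_{t-s}(x-\cdot)$ and bound the terms that do not appear in \eqref{eq:mild}, all divided by $Z_*$.

The boundary terms containing $Z\chi$ are at most $C\eps^{1-\kappa}$. Since $\chi$ is regular, $|\chi|+|\chi'|\le C\eps^{1-\kappa}$. Thus $\nu\D_x^2H_\rho(Z\chi)$ is bounded by $C\eps^{1-\kappa}\min(\rho^{-1/2},\rho^{-1})$, and its time integral by $C\eps^{1-\kappa}\log\ell$. The terms containing $g_3$ and $\tilde\sfr$ are at most $C\eps^{3-3\kappa}\ell$ and $C\eps^{5-5\kappa}\ell^2$.

We turn to the martingales, and take $\rho=t-s$ in $\phi_0$. By Young's inequality, the linear form $w\mapsto\int\phi_0\,\mathrm D\chi_n[w]$ has norm at most $C\eps^{-(n-1)\kappa}\rho^{-1/4}Z_*$ on $L^2(\T_L)$. The contributions of $\chi_2$ and $\chi_3$ are therefore at most $C_q\eps^{2-\kappa}\ell^{1/2}\le C_q\eps$ in $L^q$.

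For $\chi_1$, we replace the kernel by its total mass times a Dirac mass. By \eqref{eq:chi1}, this produces the stochastic term of \eqref{eq:mild}. As the kernel has a first moment, the error in the linear form is at most $C\min(\|\phi_0\|_{L^2},\|\phi_0'\|_{L^2})$. By \eqref{eq:Lip} and \eqref{eq:test}, the resulting martingale has quadratic variation at most
\[
C\eps^2\int_0^{\ell^2}\rho^{-1/2}\min\big(1,\rho^{-1}+\eps^{2-2\kappa}\big)\dd\rho\le C\eps^2\,.\qedhere
\]
\end{proof}

We first use this identity on a short time interval, where $E_1$ can be bounded crudely.

\begin{lemma}\label{lem:Gauss}
W.o.p., $\|U(t)\|_\infty\le\frac12\eps^{-\kappa}$ for all $t\le\tau$, and $\|U(t)-\Psi(t)\|_\infty\le\eps^{1/11}$ for all $s_1\le t\le\tau$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mild} with $t_*=(t-\eps^{-3})_+$. By \eqref{eq:test}, $|E_1|\le C\eps^{1/2-4\kappa}Z_*$. Hence w.o.p., at all grid points with $t\le\tau$,
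\[
\big|\log Z(t,x)-\log H_{t-t_*}Z(t_*)(x)\big|\le\eps^{1/5}\,.
\]
The derivative in $x$ of the second logarithm is at most $C\eps^{3/2}$. This follows from \eqref{eq:ratio} and \eqref{eq:test} if $t_*>0$, and from \eqref{eq:data} if $t_*=0$. With \eqref{eq:Lip}, we obtain w.o.p.
\begin{equation}\label{eq:osc}
|\Theta(t,x)-\Theta(t,y)|\le C\eps^{1/5}+C\eps^{3/2}|x-y|\qquad(t\le\tau,\ x,y\in\R)\,.
\end{equation}

For $s_1\le t\le\tau$, equation \eqref{eq:U} gives
\[
U(t)-\Psi(t)=S_{s_1}U(t-s_1)-S_{s_1}\Psi(t-s_1)+\eps\int_{t-s_1}^tS_{t-s}N\dd s\,.
\]
Since $N=\Pi N$, the bound \eqref{eq:S} yields $\|S_\rho N\|_\infty\le C\rho^{-1/2}\eps^{-2\kappa}$ for all $\rho>0$. The last term is thus at most $C\eps^{1-2\kappa}s_1^{1/2}=C\eps^{1/10-2\kappa}$. The middle term is bounded in Lemma~\ref{lem:kernel}. In the first term, $U_1$ and $U_2$ contribute at most $Cs_1^{-1/2}\eps^{-\kappa}$. For $U_0=\eps^{-1}(1-\D_x^2)\D_x\Theta$, we move the derivatives onto the kernel and subtract from $\Theta$ its value at $x$. By \eqref{eq:S} and \eqref{eq:osc}, the result is at most
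\[
C\eps^{-1}\big(\eps^{1/5}s_1^{-1/2}+\eps^{3/2}\big)\le C\eps^{1/10}\,.
\]
This proves the second claim, and with it the first one for $t\ge s_1$. For $t\le s_1$, the same formula started at time $0$ gives $\|U(t)\|_\infty\le1+C\eps^{-\kappa/2}$.
\end{proof}

\begin{lemma}\label{lem:LLN}
We have $\|E_1/Z_*\|_q\le C_q\eps^{1/12}$.
\end{lemma}

\begin{proof}
Let $f$ be $g_2$ or $\sfr$, and let $\varphi$ be the uniform probability density on a centred interval of length $\eps^{-1/2}$. The variable $X=\varphi*f(\Psi(s))(y)$ is a centred Gaussian polynomial of degree at most four. By Minkowski's inequality, its gradient with respect to $\Psi(s)$ has norm at most $C\|\varphi\|_{L^2}=C\eps^{1/4}$ in $L^2(\Omega\times\T_L)$. The covariance operator of $\Psi(s)$ is bounded, so the Gaussian Poincar\'e inequality and hypercontractivity give $\|X\|_q\le C_q\eps^{1/4}$.

By Lemma~\ref{lem:Gauss}, w.o.p.\ $|f(U)-f(\Psi)|\le C\eps^{1/11-3\kappa}$ on $[s_1,\tau]$. We also have $|f(U)|\le C\eps^{-4\kappa}$ up to time $\tau$. Therefore
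\begin{equation}\label{eq:avg}
\big\|\mathbf 1_{s\le\tau}\,\varphi*f(U(s))(y)\big\|_q\le C_q\eps^{1/12}\qquad(s\ge s_1)\,.
\end{equation}

The times $s\le s_1$ and $s\ge t-\eps^{-2}$ contribute at most $C\eps^{1-4\kappa}Z_*$ to $E_1$, by \eqref{eq:test}. At the other times, with $\rho=t-s$ and $j\in\{0,1\}$, the bounds \eqref{eq:Lip} and \eqref{eq:test} give
\[
\Big|\int\phi_j\,(f-\varphi*f)\Big|\le C\eps^{-4\kappa}\eps^{-1/2}\|\phi_j'\|_{L^1}\le C\eps^{1/2-5\kappa}\rho^{-j/2}Z_*\,.
\]
We estimate $\int\phi_j\,\varphi*f$ by \eqref{eq:ratio}, \eqref{eq:avg} and Minkowski's inequality. Integrating in time, we get the bound $C_q\eps^{1/12}(\eps^2\ell+\eps^4\ell^2)\le C_q\eps^{1/12}$.
\end{proof}

Let $t_j=j\ell^2$. We denote by $Y^j$ the solution on $[t_j,\infty)\times\T_L$ of
\begin{equation}\label{eq:SHE}
\mathrm dY=\nu Y''\dd t+\gamma\sigma\eps\,Y\dd\cW\,,\qquad Y(t_j)=Z(t_j\wedge\tau)\,.
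\end{equation}

\begin{lemma}\label{lem:step}
W.o.p., $|\log Z(t,x)-\log Y^j(t,x)|\le\eps^{1/13}$ for all $j$, all $t_j\le t\le t_{j+1}\wedge\tau$ and all $x$.
\end{lemma}

\begin{proof}
Let $\Delta=\mathbf 1_{t\le\tau}(Z-Y^j)$, and let $\mathcal N$ be the supremum of $\|\Delta(t,x)/Z(t_j,x)\|_q$ over $t\in[t_j,t_{j+1}]$ and $x$. It is finite by \eqref{eq:ratio} and the usual moment bounds for \eqref{eq:SHE}. We subtract the mild form of \eqref{eq:SHE} from \eqref{eq:mild}. Lemmas~\ref{lem:mild} and~\ref{lem:LLN}, the Burkholder--Davis--Gundy inequality and \eqref{eq:ratio} give
\[
\mathcal N\le C_q\eps^{1/12}+C_q\eps\ell^{1/2}\mathcal N\,.
\]
Since $\eps\ell^{1/2}\le2\eps^{1/100}$, we obtain $\mathcal N\le C_q\eps^{1/12}$. This controls $\Delta$ at grid points.

On $\{t_j\le\tau\}$, the same inequality applied to $Y^j$ gives $\|Y^j(t,x)/Z(t_j,x)\|_q\le C_q$. The mild form and \eqref{eq:Lip} then show that an increment of $Y^j$ over a parabolic distance $d\le2$, divided by $Z(t_j,x)$, has $L^q$ norm at most $C_q\eps^{1-\kappa}d^{1/2}$. Kolmogorov's criterion for $Y^j$ and \eqref{eq:Lip} for $Z$ extend the bound to all points.
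\end{proof}

\begin{proposition}\label{prop:global}
In both cases of \eqref{eq:cases}, w.o.p.\ $\tau=T$, and
\begin{equation}\label{eq:global}
|\log Z(t,x)-\log Y^i(t,x)|\le\eps^{1/30}
\end{equation}
for all $i$, all $t_i\le t\le T\wedge(t_i+\eps^{-4-c})$ and all $x$.
\end{proposition}

\begin{proof}
Equation \eqref{eq:SHE} is linear and preserves positivity \cite{Mue91}. Hence, for $t\ge t_{j+1}$, the quantity $\|\log Y^j(t)-\log Y^{j+1}(t)\|_\infty$ is bounded by its value at $t_{j+1}$. The errors of Lemma~\ref{lem:step} therefore add up. There are at most $2\eps^{-c-1/25}$ of them, and $\frac1{13}-\frac1{25}-c>\frac1{30}$. This proves \eqref{eq:global} for $t\le\tau$.

It remains to show that w.o.p.\ neither condition in \eqref{eq:tau} is met at time $\tau$. The first one is excluded by Lemma~\ref{lem:Gauss}. For the second one, we start with a rough bound. We claim that w.o.p.
\begin{equation}\label{eq:A}
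\sup_{x,y}|\log Z(t_i,x)-\log Z(t_i,y)|\le A=C\eps^{-3/100-c-\kappa}\qquad(t_i\le\tau)\,.
\end{equation}
In case (ii), this follows from \eqref{eq:ratio}, since $L/\ell\le\eps^{-1/50-c}$. In case (i), Lemmas~\ref{lem:mild} and~\ref{lem:LLN} show that w.o.p.
\[
\|\log Z(t_{j+1})-\log H_{\ell^2}Z(t_j)\|_\infty\le\eps^{1/100-\kappa}\qquad(t_{j+1}\le\tau)\,.
\]
The heat semigroup does not increase $\|\log Z\|_\infty$, and summing over $j$ gives \eqref{eq:A}.

Now let $(s,y)$ and $(t,x)$ be grid points with $s\le t\le\tau$, $t-s\le2\ell^2$ and $|x-y|\le2\ell$. Put $s_2=\eps^{-4+c}$. Let $i$ be the largest index with $t_i\le s-s_2$, or $i=0$ if there is none. Then $t-t_i\le2s_2$. Consider
\[
\Phi(t,x)=\log H_{t-t_i}Z(t_i)(x)\,.
\]
We apply Lemma~\ref{lem:Green} to $Y^i$, conditionally on the past at time $t_i$. Together with \eqref{eq:global}, it shows that w.o.p., for all such pairs, $\log Z$ and $\Phi$ differ by at most $\eps^{c/5}$ at both points.

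Suppose that $s-t_i\ge s_2$. By \eqref{eq:A}, the probability measure proportional to $H_\rho(x-z)Z(t_i,z)\dd z$ has density at most $\e^A$ with respect to $H_\rho(x-z)\dd z$. Its second moment about $x$ is thus at most $CA\rho$. This gives $|\D_x\Phi|^2+|\D_t\Phi|\le CA/s_2$ between the two points. Otherwise $i=0$, and \eqref{eq:data} gives the better bound $C\eps^4$. Since
\[
\ell^2A/s_2\le C\eps^{1/100-2c-\kappa}=C\eps^{1/250}\,,
\]
we obtain $|\Phi(t,x)-\Phi(s,y)|\le C\eps^{1/500}$. By \eqref{eq:Lip}, the supremum in \eqref{eq:tau} is then at most $1/2$ for all $t\le\tau$. Hence $\tau=T$.
\end{proof}

\appendix

\section{Estimates on the kernels}\label{app:kernels}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The second order part of $\cL$ is $\D_x^2$ on $U_0$ and $(1+\ii a)\D_x^2$ on $V$, and it generates Gaussian kernels. The rest of $\cL$ is the sum of a first order operator with constant coefficients and of convolutions with $G$ and $G'$. For $t\le1$, Duhamel's series therefore converges in every polynomially weighted $L^1$ space. Placing the $j$ derivatives on the longest time interval of each term gives \eqref{eq:S} for $t\le1$.

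Let $t\ge1$. Away from $k=0$, the symbol $\e^{t\cL(k)}$ and each of its derivatives are bounded by $C\e^{-tk^2/C}$. This follows from Lemma~\ref{lem:spec} for bounded $k$, and from the form of the second order part for large $k$. Near $k=0$, we have $\e^{t\cL(k)}=\e^{t\mu(k)}P(k)$ up to a smooth term which is exponentially small in $t$ together with its derivatives. Moreover $P(0)\Pi=0$, because the first row of $\cL(0)$ vanishes. It follows that the functions
\[
k\mapsto\e^{t\cL(k/\sqrt t)}\,,\qquad k\mapsto\sqrt t\,\e^{t\cL(k/\sqrt t)}\Pi
\]
are bounded in the Schwartz space, uniformly in $t\ge1$. This gives \eqref{eq:S} for $t\ge1$.

The same description shows that the spectral density of $\Psi$ satisfies
\[
\int_0^\infty|\e^{t\cL(k)}\Pi|^2\dd t\le\frac C{1+k^2}\,.
\]
This gives the two bounds on the covariance. It also shows that the increments of $\Psi$ over a parabolic distance $d\le2$ have variance at most $Cd$. The spectral density of $S_{s_1}\Psi$ is at most $C\e^{-s_1k^2/C}$. As $L\ge s_1^{1/2}$, the same bounds hold for this field with an extra factor $s_1^{-1/2}=\eps^{9/10}$ in the variances. Kolmogorov's criterion on unit squares and a union bound finish the proof.
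\end{proof}

\section{The stochastic heat equation at short times}

The point of the following estimate is that it is uniform in the initial condition.

\begin{lemma}\label{lem:Green}
Let $Y$ solve the equation in \eqref{eq:SHE} from a positive continuous function $f$ at time $0$. For every $q$ there is $c_q>0$ such that, if $\eps^4s\le c_q$,
\[
\big\|Y(s,x)/H_sf(x)-1\big\|_q\le C_q(\eps^4s)^{1/4}\,.
\]
\end{lemma}

\begin{proof}
The chaos expansion of $Y$ can be written as
\[
Y(s,x)=\int_\R H_s(x-y)f(y)\Big(1+\sum_{n\ge1}(\gamma\sigma\eps)^nI_n(\varrho_n^y)\Big)\dd y\,.
\]
Here $I_n$ is the iterated integral over times $0=\theta_0<\theta_1<\dots<\theta_n<s$. The function $\varrho_n^y$ is the joint density at these times of the Brownian bridge from $(0,y)$ to $(s,x)$, reduced modulo $L$.

Given the position at time $\theta_{i-1}$, the position at time $\theta_i$ is Gaussian with a variance $v_i$ determined by $2\nu/v_i=(\theta_i-\theta_{i-1})^{-1}+(s-\theta_i)^{-1}$. Since $s\le L^2$, its density modulo $L$ is at most $Cv_i^{-1/2}$. Integrating in $\theta_n,\dots,\theta_1$ in this order, we find
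\[
\|I_n(\varrho_n^y)\|_2^2\le\int\prod_{i=1}^nCv_i^{-1/2}\dd\theta_1\cdots\mathrm d\theta_n\le(C\sqrt s)^n\,.
\]
By hypercontractivity, the $n$-th term of the series has $L^q$ norm at most $(C_q\eps s^{1/4})^n$, uniformly in $y$. We sum over $n$ and use Minkowski's inequality in $y$.
\end{proof}

\end{document}
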